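\documentclass[12pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Bbar}{\overline{\B}}
\newcommand{\III}{\mathrm{III}}
\DeclareMathOperator{\DHR}{DHR}
\DeclareMathOperator{\End}{End}
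\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Inclusions of local algebras as invariants for chiral conformal field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how much of a completely rational chiral conformal net is remembered by a local algebra, the braided action of the DHR category on it, and the subalgebra cut out by a point. Giorgetti and Rehren showed, under two extra hypotheses, that the braided action classifies the nets they call prime. We show that no net is prime and that one of the two hypotheses always fails, and we prove an unconditional classification instead. For two intervals with a common endpoint, two nets give isomorphic inclusions of local algebras if and only if their DHR categories are equivalent and there is an interface between them. The inclusion determines the central charge as a real number. An interface exists whenever the nets are connected by finite index inclusions. In particular, two lattice nets give isomorphic inclusions exactly when the lattices lie in the same genus. This disproves a conjecture of Weiner on half-sided modular inclusions.
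\end{abstract}

\section{Introduction}

A quantum field theory has an algebraic side, the relative position of its local algebras, and a dynamical side, the vacuum state and the symmetries. As long as the vacuum vector is kept, very few algebras are needed to specify the theory. A strongly additive chiral net is determined by the vacuum and two half-line algebras \cite{Wie93}, \cite{GLW98}. Without the vacuum the situation is less clear. One local algebra says nothing, being the hyperfinite type $\III_1$ factor in every split model \cite{Haa87}. At the other extreme, Weiner \cite{Wei11} proved that the algebras of all intervals with endpoints in $\mathbb{N}$ determine a split net.

Two proposals have been made for the ground in between. Weiner conjectured \cite[Conj.\ 1.1]{Wei11} that a standard half-sided modular inclusion of factors $(\Omega,\N\subset\M)$ is determined by $\N\subset\M$ alone. For nets, this says that one inclusion $\A(I_1)\subset\A(I_0)$, where $I_1\subset I_0$ share an endpoint, is a complete invariant. We call it the \emph{point inclusion} of the net. Giorgetti and Rehren \cite{GR15} proposed to use the \emph{braided action} of the DHR category on $\A(I_0)$, and to find the point inclusions among its \emph{abstract points}. Their main result \cite[Prop.\ 10.1]{GR15} says that this determines a \emph{prime} net, provided that comparability of abstract points is transitive and all abstract points are unitarily equivalent.

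We decide both proposals, and determine what the two invariants do classify. For completely rational conformal nets $\A$ and $\B$ we show the following.
\begin{itemize}\itemsep0mm
\item The braided action depends only on the abstract DHR category. No net is prime, and every net has infinitely many inequivalent abstract points (Section \ref{sec:braided} and Corollary \ref{cor:c}).
\item The point inclusion determines the DHR category and the central charge (Proposition \ref{prop:dhr} and Corollary \ref{cor:c}).
\item The point inclusions of $\A$ and $\B$ are isomorphic if and only if the DHR categories are equivalent and there is an \emph{interface} between $\A$ and $\B$. The same condition governs the braided action together with any finite nonempty set of geometric points (Theorem \ref{thm:main}).
\item An interface exists if $\A$ and $\B$ are connected by a chain of finite index inclusions. Hence lattice nets have isomorphic point inclusions if and only if the lattices are in the same genus, and Weiner's conjecture fails already at $c=2$ (Corollary \ref{cor:lattice} and Example \ref{ex:23}).
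\end{itemize}
One would like to replace the existence of an interface by the equality $c_\A=c_\B$ for all nets. We prove that the former implies the latter when the categories agree, but we do not prove the converse in general, see Section \ref{sec:concl}.

The statement on braided actions is a short consequence of the uniqueness theorem of Popa \cite{Pop95} and Izumi \cite{Izu15}. The work lies in the other statements.

To recover the central charge, we split the modular flow of $\A(I_1)$ into two flows, one for each endpoint, and extract a phase from their commutator. The definition is modelled on the three-leg formula for exchange statistics \cite{LW03}, and is related in spirit to the modular commutator of Kim, Shi, Kato and Albert \cite{KSKA22}, but it does not depend on a state. The closest rigorous invariants we know of come from permutation anomalies, and see $c$ at most modulo 24 \cite{Sop25}, \cite{JST26}. Jones, Sopenko and Thorngren \cite{JST26} announce, without proof, that $c\neq0$ obstructs a tensor product structure for discretized holomorphic nets.

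To construct isomorphisms, we multiply both nets by the conjugate of one of them and pass to a maximal two-dimensional theory. An interface makes its local algebras split into a left and a right tensor factor, and we apply the Popa--Izumi theorem to each factor separately. For diagonal theories a factorization of this kind is \cite[Thm.\ E]{JST26}. Multiplication by the conjugate is the usual Brauer group argument, which also underlies that paper.

\section{Conformal nets and point inclusions}\label{sec:prelim}

We identify the circle with $\RR\cup\{\infty\}$. An interval $I$ is a nonempty, nondense, open, connected subset, $I'$ is the interior of its complement, and $L\Subset I$ means $\overline L\subset I$. By a \textbf{conformal net} we mean a nontrivial, irreducible, diffeomorphism covariant local net on the circle which is completely rational \cite{KLM01}: it is split, strongly additive, and has finite two-interval index $\mu$. We write $\Omega$ for the vacuum vector, $\omega$ for the vacuum state, $c_\A$ for the central charge, and $\DHR\{\A\}$ for the unitary modular tensor category of finite-dimensional DHR endomorphisms. Those localized in $I$ form the equivalent subcategory $\DHR^I\{\A\}$. Equivalences of DHR categories are always unitary and braided. The hyperfinite type $\III_1$ factor is denoted by $\cR$.

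\begin{definition}
Let $p$ be a point of an interval $I_0$. Let $I_1$ and $I_2$ be the left and right components of $I_0\smallsetminus\{p\}$, let $I_3=I_0'$, and put $\M_k=\A(I_k)$. The \textbf{point inclusion} of $\A$ is $\M_1\subset\M_0$.
\end{definition}

By M\"obius covariance its isomorphism class does not depend on $I_0$ and $p$. The pair $(\M_1,\M_2)$ is what \cite{GR15} calls an \emph{honest point} of $\M_0$. Duality and strong additivity give
\begin{equation}\label{eq:triple}
\M_i'=\M_j\vee\M_k,\qquad \{i,j,k\}=\{1,2,3\}.
\end{equation}
An isomorphism between type $\III$ factors on separable Hilbert spaces is spatial. So two point inclusions are isomorphic if and only if the ordered triples $(\M_1,\M_2,\M_3)$ are unitarily equivalent.

We also need nets which are not chiral. Put $\Bbar(I)=\B(jI)$, where $j$ is an orientation reversing M\"obius involution, whose choice does not matter up to isomorphism. Then $\A\otimes\Bbar$ is the restriction to time zero of the two-dimensional net with chiral components $\A$ and $\B$. We call \textbf{time-zero net} a conformal net, a net $\A\otimes\Bbar$, or an irreducible finite index local extension of the latter. The following facts are standard, see \cite{LR95}, \cite{KLM01}, \cite[Sec.\ 2]{KL04}, \cite{BKL15}.
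\begin{itemize}\itemsep0mm
\item A time-zero net $\cP$ is a M\"obius covariant net on the circle with invariant vacuum, though not necessarily of positive energy. It is Haag dual, strongly additive and split, and $\cP(I)\cong\cR$. The modular conjugation of $(\cP(I),\Omega)$ acts as the M\"obius reflection fixing the endpoints of $I$.
\item Irreducible finite index local extensions $\cP\subset\D$ correspond to irreducible commutative Q-systems in $\DHR\{\cP\}$, and $\mu_\D=\mu_\cP/[\D:\cP]^2$. The Q-system is called \emph{Lagrangian} if $\mu_\D=1$.
\item $\DHR\{\A\otimes\Bbar\}\simeq\DHR\{\A\}\boxtimes\DHR\{\B\}^{\mathrm{rev}}$. For $\A=\B$ this category contains the Longo--Rehren Q-system, which is Lagrangian.
\end{itemize}
Point inclusions of time-zero nets are defined as above.

For a subfactor $\cS\subset\M$ write $\cS^c=\cS'\cap\M$. We call $\cS$ a \emph{tensor factor} of $\M$ if multiplication gives an isomorphism $\cS\otimes\cS^c\cong\M$. Then $\cS$ is also a tensor factor of every intermediate von Neumann algebra, by the splitting theorem of Ge and Kadison \cite{GK96}. If $\M$ acts standardly with modular conjugation $J$, uniqueness of the standard form identifies the Hilbert space with $L^2(\cS)\otimes L^2(\cS^c)$, and $J$ with the product of the two modular conjugations.

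A \emph{realization} of a unitary fusion category on a factor $\M$ is a fully faithful unitary tensor functor into $\End(\M)$. An isomorphism $\Phi$ of factors \emph{intertwines} two realizations $F_1,F_2$ if the tensor functors $\Phi\circ F_1(\cdot)\circ\Phi^{-1}$ and $F_2$ are unitarily monoidally isomorphic.

\begin{proposition}\label{prop:izumi}\emph{\cite{Pop95}, \cite[Thm.\ 2.2]{Izu15}.}
Any two realizations of a unitary fusion category on hyperfinite type $\III_1$ factors are intertwined by an isomorphism of the factors.
\end{proposition}

\section{Braided actions and prime nets}\label{sec:braided}

The braided action of $\A$ is the realization $\DHR^{I_0}\{\A\}\hookrightarrow\End(\M_0)$ given by restriction. Its image is closed under unitary equivalence. Two braided actions are isomorphic if an isomorphism of the factors carries one image onto the other and preserves the braiding operators \cite[Sec.\ 3]{GR15}.

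\begin{proposition}\label{prop:braided}
The braided actions of $\A$ and $\B$ are isomorphic if and only if $\DHR\{\A\}\simeq\DHR\{\B\}$.
\end{proposition}

\begin{proof}
Necessity is clear. Given an equivalence, Proposition \ref{prop:izumi} yields $\Phi:\A(I_0)\to\B(I_0)$ such that conjugation by $\Phi$ is monoidally isomorphic to it. Conjugation by $\Phi$ maps one image onto the other, since both are closed under unitary equivalence. It is braided, being monoidally isomorphic to a braided functor.
\end{proof}

Abstract points are certain pairs $(\N,\N^c)$ of subfactors of $\M_0$, which include the honest points \cite[Def.\ 6.1]{GR15}. What matters here is that they are defined in terms of the braided action only. A net is \emph{prime} \cite[Def.\ 8.5]{GR15} if its DHR category is prime and the following holds for all abstract points $(\N,\N^c)$, $(\M,\M^c)$: if $(\N\vee\M^c)^{cc}=\N\vee\M^c$, then $\M\subset\N$.

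\begin{corollary}\label{cor:noprime}
No net is prime.
\end{corollary}

\begin{proof}
Let $\cE$ be the $E_8$ lattice net, which has $\mu=1$. Primality is a property of the braided action, so by Proposition \ref{prop:braided} it is enough to show that $\A\otimes\cE$ is not prime. This is \cite[Ex.\ 8.8]{GR15}. Indeed, let $L_1\subsetneq L_2\subsetneq I_0$ be intervals with the same left endpoint. The algebras $\N=\A(I_1)\otimes\cE(L_1)$ and $\M=\A(I_1)\otimes\cE(L_2)$ define abstract points. Since $\mu_\cE=1$, the algebra $\N\vee\M^c$ is the relative commutant of $1\otimes\cE(L_2\smallsetminus \overline{L_1})$. But $\M\not\subset\N$.
\end{proof}

This section has not used diffeomorphism covariance, so it applies to all the nets considered in \cite{GR15}.

\section{Charges seen from a point}\label{sec:charges}

\begin{lemma}\label{lem:dhr}
An endomorphism $\rho$ of $\M_1$ is the restriction of a DHR endomorphism localized in $I_1$, possibly of infinite dimension, if and only if for $k=2$ and $k=3$ the map $xy\mapsto\rho(x)y$, where $x\in\M_1$ and $y\in\M_k$, extends to a normal homomorphism on $\M_1\vee\M_k$.
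\end{lemma}

\begin{proof}
The condition is necessary because $\M_1\vee\M_k$ is a local algebra. Conversely, the two extensions and the identity map of $\M_2\vee\M_3$ are normal representations of the algebras of the intervals $I_1',I_2',I_3'$, which cover the circle. They agree on overlaps. By strong additivity, the images of algebras of disjoint subintervals commute. Representations attached to an open cover which have these two properties extend to a representation of the net \cite[Lem.\ 1.9]{BDH15}. The extension is the identity on $\A(I_1')$, so it is a DHR endomorphism localized in $I_1$.
\end{proof}

\begin{proposition}\label{prop:dhr}
Every isomorphism $\Phi:\A(I_0)\to\B(I_0)$ with $\Phi(\A(I_1))=\B(I_1)$ is an isomorphism of braided actions. In particular, the point inclusion determines the DHR category.
\end{proposition}

\begin{proof}
The criterion of Lemma \ref{lem:dhr}, and finiteness of the index, refer only to the triple $(\M_1,\M_2,\M_3)$. So $\Phi$ carries $\DHR^{I_1}\{\A\}$ onto $\DHR^{I_1}\{\B\}$, and likewise for $I_2$. Every object of $\DHR^{I_0}\{\A\}$ can be moved into either of $I_1$, $I_2$ by a unitary of $\M_0$, hence $\Phi$ matches the two images. The braiding is determined by naturality and by $\varepsilon_{\rho,\sigma}=1$ for $\rho$ localized in $I_1$ and $\sigma$ in $I_2$. So it is preserved.
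\end{proof}

\section{Modular flow and the central charge}\label{sec:c}

Let $(\M_1,\M_2,\M_3)$ be any triple of factors satisfying (\ref{eq:triple}), and let $\varphi$ be a faithful normal state of $\M_1$. The crossed product $\M_1\rtimes_{\sigma^\varphi}\RR$ is generated by $\M_1$ and unitaries $\lambda(t)$ implementing the modular group. A change of state multiplies $\lambda(t)$ by a Connes cocycle. Every automorphism $\alpha$ of $\M_1$ has a canonical extension, given by
\[
\tilde\alpha(\lambda(t))=[D(\varphi\circ\alpha^{-1}):D\varphi]_t\,\lambda(t).
\]
The map $\alpha\mapsto\tilde\alpha$ is a homomorphism, does not depend on $\varphi$, and sends $\Ad u$ to $\Ad u$ \cite{HS90}.

\begin{definition}
A \textbf{splitting at time $t$} is a pair of unitaries $U\in\M_3'$ and $V\in\M_2'$, both normalizing each of $\M_1,\M_2,\M_3$, such that the automorphisms $\alpha=\Ad U$ and $\beta=\Ad V$ of $\M_1$ satisfy $\alpha\beta=\Ad w\circ\sigma^\varphi_t$ for a unitary $w\in\M_1$. A \textbf{splitting of the modular flow} is a pair of one-parameter groups $U_t,V_t$ which form a splitting at time $t$ for every $t\in\RR$.
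\end{definition}

Given a splitting at time $t$, put $z=w\lambda(t)$. Up to a phase, $z$ depends neither on $w$ nor on $\varphi$, and it implements $\alpha\beta$ on $\M_1$. The unitary $VUV^*U^*$ commutes with $\M_2$ and $\M_3$, so it belongs to $\M_1$. The unitary $\tilde\alpha^{-1}(z)z^*$ also belongs to $\M_1$, and both implement $\beta\alpha\beta^{-1}\alpha^{-1}$. Hence there is a phase $\vartheta(U,V)$ with
\begin{equation}\label{eq:theta}
\tilde\alpha^{-1}(z)\,z^*=\vartheta(U,V)\,VUV^*U^*.
\end{equation}
It is invariant under unitary equivalence of triples.

\begin{lemma}\label{lem:gauge}
The phase $\vartheta(U,V)$ does not change if $U$ is multiplied by unitaries of $\M_1$ or $\M_2$, or $V$ by unitaries of $\M_1$ or $\M_3$.
\end{lemma}

\begin{proof}
It does not matter on which side we multiply, as $U$ and $V$ normalize the three algebras. Let $a\in\M_1$ be unitary. Replacing $U$ by $aU$ replaces $z$ by $az$, and multiplies both $\tilde\alpha^{-1}(z)z^*$ and $VUV^*U^*$ on the right by $\alpha\beta\alpha^{-1}(a)a^*$. Replacing $V$ by $Va$ replaces $z$ by $za$, and multiplies both on the right by $\alpha\beta(\alpha^{-1}(a)a^*)$. Finally, replacing $U$ by $yU$ with $y\in\M_2$, or $V$ by $yV$ with $y\in\M_3$, leaves $\alpha$, $\beta$ and $z$ alone and conjugates $VUV^*U^*\in\M_1$ by $y$. This has no effect.
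\end{proof}

To compute $\vartheta$ we must control the phase of a Connes cocycle. The next estimate is enough.

\begin{lemma}\label{lem:firstlaw}
Let $\Omega,\Psi$ be cyclic and separating unit vectors for a von Neumann algebra $\M$, with vector states $\omega,\psi$. Then
$|\omega([D\psi:D\omega]_t)-1|\leq C_t\|\Psi-\Omega\|^2$,
where $C_t$ depends only on $t$.
\end{lemma}

\begin{proof}
Write $\Psi=v\Xi$, with $\Xi$ in the natural cone of $\Omega$ and $v\in\M'$ unitary. The form $(x,y)\mapsto\langle\Omega,xJyJ\,\Xi\rangle$ on $\M'$ is positive, because $xJxJ$ preserves the cone. The Schwarz inequality for the pair $(v,1)$ gives $|\langle\Omega,\Psi\rangle|^2\leq\langle\Omega,\Xi\rangle$, cf.\ \cite{Rag82}. Hence
\[
\|\Xi-\Omega\|^2\leq2(1-|\langle\Omega,\Psi\rangle|^2)\leq2\|\Psi-\Omega\|^2.
\]
Let $\nu$ be the spectral measure of the relative modular operator $\Delta_{\psi,\omega}$ in the vector $\Omega$. Since $\Delta_{\psi,\omega}^{1/2}\Omega=\Xi$, we have $\int y\,d\nu=1$ and $\int(\sqrt y-1)^2d\nu=\|\Xi-\Omega\|^2$. Moreover $\omega([D\psi:D\omega]_t)=\int y^{it}d\nu$. It remains to observe that $|y^{it}-1-it(y-1)|/(\sqrt y-1)^2$ is bounded on $(0,\infty)$.
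\end{proof}

\begin{proposition}\label{prop:spin}
The triple of a conformal net $\A$ admits a splitting of the modular flow, and every such splitting satisfies
\[
\vartheta(U_t,V_t)=\exp\big(\pm i\pi c_\A t^2/12\big),\qquad t\in\RR.
\]
The sign is fixed by orientation conventions and is the same for all nets.
\end{proposition}

\begin{proof}
\emph{Step 1: all splittings give the same phases.} Let $(U_t,V_t)$ and $(U^\circ_t,V^\circ_t)$ be two splittings, and put $\delta_t=\alpha_t^{-1}\alpha^\circ_t$. This automorphism of $\M_1$ is implemented by $U_t^*U^\circ_t\in\M_3'$. It coincides with $\beta_t(\beta^\circ_t)^{-1}$ up to an inner automorphism, so it is also implemented by a unitary in $\M_2'$. By Lemma \ref{lem:dhr}, $\delta_t$ is a DHR automorphism.

The classes of the DHR automorphisms localized in $I_1$ form a finite subgroup $\Gamma\subset\Out(\M_1)$. By Lemma \ref{lem:dhr} again, $\alpha_s$ normalizes $\Gamma$. The divisible group $\RR$ can only act trivially on a finite set. So the identity $\delta_{t+s}=\alpha_s^{-1}\delta_t\alpha_s\delta_s$ shows that $t\mapsto[\delta_t]$ is a homomorphism $\RR\to\Gamma$, which must be trivial. Thus $\delta_t$ is inner, and so is $\beta_t(\beta^\circ_t)^{-1}$. By (\ref{eq:triple}), $U^\circ_t$ differs from $U_t$ by a unitary of $\M_1$ times a unitary of $\M_2$. In the same way $V^\circ_t$ differs from $V_t$ by unitaries of $\M_1$ and $\M_3$. Now apply Lemma \ref{lem:gauge}.

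\emph{Step 2: a geometric splitting.} Take $I_1=(0,\infty)$, $I_2=(-\infty,-1)$, $I_3=(-1,0)$ and $\varphi=\omega$. Let $\chi$ and $\chi_0$ be smooth real functions on the circle, supported in small disjoint neighbourhoods of $\infty$ and $0$ and equal to $1$ near these points. Consider the vector fields $\xi=\chi(x)x\partial_x$ and $\eta=\chi_0(x)x\partial_x$. With $T$ the stress-energy tensor, put
\[
U_s=e^{isT(\xi)}\in\M_3',\qquad V_s=e^{isT(\eta)}\in\M_2'.
\]
These unitaries implement the flows of $\xi$ and $\eta$, so they normalize each $\M_k$. They commute by locality.

On $I_1$ the flow of $\xi+\eta$ has the form $x\mapsto h_s(e^sx)$, where $h_s$ is a diffeomorphism with compact support in $I_1$. Let $w_s\in\M_1$ implement $h_s$. By the Bisognano--Wichmann property, the dilation by $e^s$ acts on $\M_1$ as $\sigma_t^\omega$, where $s=\pm2\pi t$. So after this change of parameter we have a splitting of the modular flow, with $z_s=w_s\lambda(t)$.

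\emph{Step 3: its phase.} Since $\alpha_r$ commutes with $\alpha_s\beta_s$, we have $\tilde\alpha_r(z_s)=k(r,s)z_s$ for a phase $k(r,s)$. It is multiplicative in $r$. It is also multiplicative in $s$, because $z_sz_{s'}$ is a multiple of $z_{s+s'}$. By (\ref{eq:theta}) the phase we want is $k(-s,s)$. The defining equation reads
\[
[D(\omega\circ\alpha_r^{-1}):D\omega]_t=k(r,s)\,\alpha_r(w_s^*)w_s.
\]
Fix $s$, apply $\omega$, and let $r\to0$. The vectors $\Omega$ and $w_s\Omega$ lie in the domain of $L_0$, hence of $T(\xi)$. The state $\omega\circ\alpha_r^{-1}$ is given by the vector $U_r\Omega=\Omega+O(r)$. By Lemma \ref{lem:firstlaw} the left side gives $1+O(r^2)$. On the right, using $\langle\Omega,T(\xi)\Omega\rangle=0$,
\[
\omega(\alpha_r(w_s^*)w_s)=\langle w_sU_r^*\Omega,U_r^*w_s\Omega\rangle=1-ir\kappa(s)+o(r),
\]
where $\kappa(s)=\langle w_s\Omega,T(\xi)w_s\Omega\rangle$. Therefore $k(r,s)=e^{ir\kappa(s)}$, and $\kappa$ is additive.

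The transformation law of the stress-energy tensor \cite{FH05} gives
\[
\kappa(s)=-\frac{c_\A}{24\pi}\int_0^\infty x\chi(x)\,\{h_s^{-1},x\}\,dx,
\]
with the Schwarzian derivative $\{\cdot,x\}$. So $\kappa$ is smooth, hence linear. To first order, $h_s(x)=x+sxf(x)$ with $f=\chi+\chi_0-1$, and $f=\chi-1$ on the support of $\chi$. Substituting $x=e^y$ we have $(xf)'''=x^{-2}(\partial_y^3f-\partial_yf)$, and so
\[
\kappa'(0)=\frac{c_\A}{24\pi}\int_\RR\chi\,(\partial_y^3\chi-\partial_y\chi)\,dy=-\frac{c_\A}{48\pi}.
\]
Hence $k(-s,s)=\exp(ic_\A s^2/48\pi)$, and $s^2=4\pi^2t^2$.
\end{proof}

\begin{corollary}\label{cor:c}
Conformal nets with isomorphic point inclusions have the same central charge. The braided action of every conformal net has infinitely many unitarily inequivalent abstract points.
\end{corollary}

\begin{proof}
A unitary equivalence of triples transports splittings and preserves $\vartheta$. This gives the first statement, since $t$ is arbitrary. For the second, let $\cE$ be the $E_8$ net. By Proposition \ref{prop:braided}, an honest point of $\A\otimes\cE^{\otimes n}$ can be transported to an abstract point of $\A(I_0)$. The central charges $c_\A+8n$ distinguish these points.
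\end{proof}

\section{Interfaces}\label{sec:interfaces}

Let $\cP$ be a time-zero net and $K$ an interval. Let $\fP$ be the $C^*$-algebra generated by the algebras $\cP(L)$ with $L\Subset K$. A representation $\pi$ of $\fP$ is \emph{locally normal} if it is normal on each of them. Given an interval $G\Subset K$, let $\cX$ and $\cY$ be the von Neumann algebras generated by the $\pi(\cP(L))$ with $L$ to the left, respectively to the right, of $G$. We say that $\pi$ is \emph{split at $G$} if multiplication extends to a normal homomorphism on $\cX\otimes\cY$. Both properties pass to subrepresentations.

\begin{definition}
A \textbf{cut} of $\cP$ is an irreducible, locally normal representation of $\fP$ which is split at some $G\Subset K$. An \textbf{interface} between conformal nets $\A$ and $\B$ is a cut of $\A\otimes\Bbar$.
\end{definition}

The choice of $K$ is immaterial by M\"obius covariance. In an interface, one should think of $\A$ as living on one half of a circle and of $\B$ on the other half. The split condition says that the two junctions are independent. No covariance or energy condition is imposed.

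In a cut, $\cX$ is a factor. Indeed, a central element commutes with the local algebras on both sides of the left endpoint of $G$, hence with $\pi(\fP)$ by strong additivity. The same holds for $\cY$. So $\cX\vee\cY\cong\cX\otimes\cY$. Its commutant contains $\pi(\cP(G))$ and is properly infinite, so this isomorphism is spatial. Thus there is a type I factor $\cF$ with
\begin{equation}\label{eq:typeI}
\cX\subset\cF,\qquad\cY\subset\cF'.
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $\cP\subset\D$ be an irreducible finite index inclusion of time-zero nets. Then $\cP$ has a cut if and only if $\D$ has one.
\end{lemma}

\begin{proof}
Let $d^2$ be the index, let $\fP\subset\fD$ be the two $C^*$-algebras, and let $G$ be the interval at which the given cut is split. By \cite{LR95} there is a canonical endomorphism $\gamma:\fD\to\fP$ whose restriction to $\fP$ is localized in $G$. It maps $\D(L)$ normally into $\cP(L)$ for $L\supset G$. There are isometries $v\in\D(G)$, $w\in\cP(G)$ such that, for $x\in\fD$ and $a\in\fP$,
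\[
vx=\gamma(x)v,\qquad wa=\gamma(a)w,\qquad w^*v=w^*\gamma(v)=d^{-1}.
\]
The conditional expectation $E(x)=w^*\gamma(x)w$ maps each $\D(L)$ onto $\cP(L)$, and $x=d^2E(xv^*)v$. In this last formula $v$ can be replaced by an isometry localized in any other subinterval, by multiplying it with a charge transporter.

Let $\pi$ be a cut of $\D$; we omit it from the notation. Its restriction to $\fP$ is locally normal and split. If $q\in\fP'$ is a nonzero projection, then $v^*qv$ commutes with $\fD$ and is a scalar. This scalar is at least $d^{-2}$, since $v^*qv\geq v^*wqw^*v=d^{-2}q$. So $\fP'$ contains at most $d^2$ mutually orthogonal nonzero projections. Hence the restriction has an irreducible subrepresentation, which is a cut of $\cP$.

Conversely, let $\pi$ be a cut of $\cP$, and consider the locally normal representation $\hat\pi=\pi\circ\gamma$ of $\fD$. Its commutant is finite-dimensional by the same argument: a nonzero projection $q$ in it gives a scalar $w^*qw\geq w^*\gamma(v)q\gamma(v)^*w=d^{-2}q$. It remains to show that $\hat\pi$ is split at $G$. Let $\hat\cX,\hat\cY$ be its left and right algebras. For $x\in\fD$ localized on either side of $G$ we have
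\[
\hat\pi(E(x))=\pi(E(x))=\pi(w)^*\hat\pi(x)\pi(w).
\]
So $E$ extends to normal completely positive maps $\hat\cX\to\cX$ and $\hat\cY\to\cY$. Choose versions $v_-$ and $v_+$ of $v$ localized to the left and to the right of $G$. In the representation $\hat\pi$, locality gives
\[
xy=d^4\,E(xv_-^*)\,E(yv_+^*)\,v_-v_+,\qquad x\in\hat\cX,\ y\in\hat\cY.
\]
The right side is a normal function of $x\otimes y$, because $\pi$ is split.
\end{proof}

Call two conformal nets \textbf{commensurable} if they are connected by a finite chain of irreducible finite index inclusions of conformal nets, each going in either direction. This is the analogue for nets of orbifold equivalence \cite{MR24}.

\begin{proposition}\label{prop:interface}
There is an interface between $\A$ and $\B$ in each of the following cases.
\begin{itemize}\itemsep0mm
\item[(i)] $\A$ and $\B$ are commensurable.
\item[(ii)] $\A$ and $\B$ have isomorphic point inclusions.
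\end{itemize}
\end{proposition}

\begin{proof}
We start with (ii). By \cite[Sec.\ 1.3, statement I]{Wei11}, if the point inclusions are isomorphic, then for every $n$ there is a unitary $W_n$ with
\begin{equation}\label{eq:weiner}
W_n\A(k,l)W_n^*=\B(k,l)\quad\text{for all integers }0\leq k<l\leq n.
\end{equation}
Take $K=(0,3)$ and $G=(1,2)$, and let $j$ be the reflection fixing $0$ and $3$. On the vacuum space of $\B$ put $\pi(a\otimes b)=W_3aW_3^*\,b$, for $a\in\A(L)$, $b\in\B(jL)$ and $L\Subset K$. This is locally normal because $\B(K)$ and $\B(jL)$ form a split pair. It is irreducible because it generates $\B(K)\vee\B(K')$. The algebras $\cX$ and $\cY$ are contained in local algebras of $\B$ for two intervals with disjoint closures, one around $0$ and one around $3$. So $\pi$ is split at $G$.

In particular $\B\otimes\Bbar$ has a cut. For (i), tensor a chain from $\B$ to $\A$ with $\Bbar$ and apply Lemma \ref{lem:transfer} at each step.
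\end{proof}

\section{Factorization of local algebras}\label{sec:factor}

\begin{definition}
The \textbf{trivial point inclusion} is
$\cR\otimes\cR\otimes1\subset\cR\otimes B(L^2(\cR))\otimes\cR$.
\end{definition}

Its triple is the tensor product of $(\cR,\cR',\CC)$, acting on $L^2(\cR)$, with the two cyclic permutations of this triple. We show that every point inclusion absorbs the trivial one, and that a net with $\mu=1$ and a cut has trivial point inclusion. The first lemma is a localized form of a standard construction of tensor factors from central sequences, cf.\ \cite{Con75}.

\begin{lemma}\label{lem:absorb}
Let $\cP$ be a time-zero net, and let $L\subset I$ be intervals with a common endpoint. Then $\cP(I)$ has a tensor factor which is isomorphic to $\cR$ and contained in $\cP(L)$.
\end{lemma}

\begin{proof}
Put $\M=\cP(I)$. Let $\varphi_n$ be a state of $M_2(\CC)$ whose eigenvalues have ratio $2$ for even $n$ and $3$ for odd $n$. Fix a unital copy $\cS_0$ of $M_2(\CC)$ in the algebra of an interval $\Subset I$. Let $\psi_n$ be a faithful normal product state of $\M=\cS_0\otimes\cS_0^c$ with first factor $\varphi_n$.

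On a type $\III_1$ factor any two faithful normal states are approximately unitarily equivalent \cite{CS78}. So there is a unitary $u_n\in\M$ with $\|\psi_n\circ\Ad u_n^*-\omega\|<2^{-n}$. By Kaplansky's theorem we can choose it localized in an interval $\Subset I$. Put $\cS_n=u_n\cS_0u_n^*$, and let $E_n:\M\to\cS_n^c$ be the slice map defined by $\varphi_n$. Then
\[
\|\omega\circ E_n-\omega\|<2^{1-n}.
\]
The dilations of $I$ preserve $\M$ and $\omega$. Applying them, we can arrange that the $\cS_n$ are localized in pairwise disjoint subintervals of $L$ which converge to the common endpoint. The $E_n$ then commute, and $\omega\circ E_1\cdots E_n$ converges in norm to a normal state $\psi$ which is invariant under every $E_n$.

Let $\cS=\bigvee_n\cS_n$. An operator localized in an interval $\Subset I$ commutes with all but finitely many $\cS_n$. Expanding it in the matrix units of these finitely many shows that it lies in $\cS\vee\cS^c$. Hence $\M=\cS\vee\cS^c$, and both $\cS$ and $\cS^c$ are factors. The normal state $\psi$ is a product state for this pair, so its GNS representation identifies $\M$ with $\cS\otimes\cS^c$. Finally $\psi$ restricts to $\bigotimes_n\varphi_n$ on $\cS$. So $\cS$ is the tensor product of the Powers factors with parameters $1/2$ and $1/3$, which is $\cR$.
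\end{proof}

\begin{proposition}\label{prop:absorb}
The point inclusion of a time-zero net is isomorphic to its tensor product with the trivial point inclusion.
\end{proposition}

\begin{proof}
Let $J$ be the modular conjugation of $(\M_1,\Omega)$. Apply Lemma \ref{lem:absorb} to $I_1$, with $L$ adjacent to $I_2$ and so small that its mirror image lies in $I_2$. We get a tensor factor $\cS\cong\cR$ of $\M_1$ with $J\cS J\subset\M_2$. The Hilbert space is $L^2(\cS)\otimes L^2(\cS^c)$, and $J\cS J=\cS'\otimes1$. Since $\M_2$ commutes with $\cS$, the splitting theorem gives $\M_2=\cS'\otimes\N_2$ for some $\N_2$. Since $\M_3$ commutes with $\cS\vee J\cS J$, it has the form $1\otimes\N_3$.

So the triple has $(\cR,\cR',\CC)$ as a tensor factor. As $\cR\otimes\cR\cong\cR$, it absorbs $(\cR,\cR',\CC)$. By symmetry it absorbs the two cyclic permutations as well.
\end{proof}

\begin{proposition}\label{prop:factor}
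Let $\D$ be a time-zero net with $\mu_\D=1$ which has a cut. Let $J$ be the modular conjugation of $(\D(-\infty,0),\Omega)$. There is an interval $G\Subset(-\infty,0)$ such that the following holds whenever $I_1=(-a,0)\Supset G$ and $I_0=(-a,a)$.
\begin{itemize}\itemsep0mm
\item[(i)] $\D(I_1)=\cQ^-\otimes\cQ^+$ with $\cQ^\pm\cong\cR$. The factor $\cQ^-$ is localized to the left of the right endpoint of $G$, and $\cQ^+$ to the right of its left endpoint.
\item[(ii)] $\D(I_0)=\cQ^-\otimes B(L^2(\cQ^+))\otimes J\cQ^-J$. Here $\cQ^+$ acts standardly on $L^2(\cQ^+)$, and $\Ad J$ acts on the middle factor as the modular conjugation does.
\end{itemize}
In particular, the point inclusion of $\D$ is trivial.
\end{proposition}

\begin{proof}
We work first in the cut, which is split at some $G\Subset K$. Choose $G\Subset H\Subset K$. Let $\cX_H\subset\cX$ and $\cY_H\subset\cY$ be generated by the observables to the left and to the right of $H$. We claim that
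\begin{equation}\label{eq:duality}
\D(H)'=\cX_H\vee\cY_H.
\end{equation}
Take intervals $H\Subset H_1\subset H_2\subset\dots\Subset K$ exhausting $K$, and a type I factor $\cF_1$ with $\D(H)\subset\cF_1\subset\D(H_1)$. Then $\D(H)'=(\D(H)'\cap\cF_1)\otimes\cF_1'$. By irreducibility $\cF_1'$ is generated by the algebras $\cF_1'\cap\D(H_n)$. So $\D(H)'$ is generated by the algebras $\D(H)'\cap\D(H_n)$. Since $\mu_\D=1$, each of these is generated by the algebras of the two components of $H_n\smallsetminus\overline H$. This proves (\ref{eq:duality}).

With $\cF$ as in (\ref{eq:typeI}), taking commutants gives
\[
\D(H)=\cS^-\otimes\cS^+,\qquad\cS^-=\cX_H'\cap\cF,\quad\cS^+=\cY_H'\cap\cF'.
\]
The factor $\cS^-$ contains the algebra of the left component of $H\smallsetminus\overline G$, and $\cS^+$ contains that of the right component. They commute, so by duality they are localized as required in (i).

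This is a statement about the abstract algebra $\D(H)$. We now return to the vacuum representation and take $H=(-\infty,0)$ by M\"obius covariance. Put $\cQ^+=\cS^+\subset\D(I_1)$ and $\cQ^-=\cS^-\cap\D(I_1)$. The splitting theorem gives $\D(I_1)=\cQ^-\otimes\cQ^+$. Both factors are injective. Each contains the algebra of an interval at one end of $I_1$, hence has $\cR$ as a tensor factor by Lemma \ref{lem:absorb}. So $\cQ^\pm\cong\cR$ \cite{Haa87}.

The vacuum space is $L^2(\cS^-)\otimes L^2(\cQ^+)$. By strong additivity,
\[
\D(I_0)=\D(I_1)\vee J\D(I_1)J=(\cQ^-\vee J\cQ^-J)\otimes B(L^2(\cQ^+)).
\]
The algebras $\cQ^-$ and $J\cQ^-J$ are localized in intervals with disjoint closures. By the split property they generate their tensor product.
\end{proof}

\section{Classification of point inclusions}\label{sec:class}

We first treat nets $\A\otimes\Bbar$ which have a cut. For later use we keep track of the action of the isomorphism on DHR endomorphisms.

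\begin{proposition}\label{prop:nonchiral}
Let $\cP$ and $\cP^\sharp$ be time-zero nets of the form $\A\otimes\Bbar$, both having a cut. Suppose that their DHR categories are identified, by equivalences, with a category $\Z$ which contains a Lagrangian Q-system $\Theta$. Then there is an isomorphism $\Psi:\cP(I_0)\to\cP^\sharp(I_0)$ such that $\Psi(\cP(I_k))=\cP^\sharp(I_k)$ for $k=1,2$, and whose restriction to $\cP(I_1)$ intertwines the two realizations of $\Z$.
\end{proposition}

\begin{proof}
Let $\D$ and $\D^\sharp$ be the extensions defined by $\Theta$. They have $\mu=1$, and they have cuts by Lemma \ref{lem:transfer}. Apply Proposition \ref{prop:factor} to both, enlarging $G$ so that the same intervals $G$, $I_1$, $I_0$ serve for the two nets. By M\"obius covariance it is enough to treat this choice of $I_1\subset I_0$. Put
\[
\N=\cP(I_1)\subset\M=\D(I_1)=\cQ^-\otimes\cQ^+,
\]
and mark the corresponding objects for $\D^\sharp$ with $\sharp$.

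\emph{Step 1: the dual category.} We recall the categorical description of $\N\subset\M$, see \cite{BKLR15}, \cite{BKL15}. Let $\cT$ be the unitary fusion category of $\Theta$-$\Theta$ bimodules in $\Z$. The inclusion defines a realization $F:\cT\to\End(\M)$. The category $\cT$ contains the dual Q-system $\hat\Theta$, which $F$ carries to the Q-system of a canonical endomorphism of $\N\subset\M$. Conversely, $F(\hat\Theta)$ determines $\N$ up to conjugation by a unitary of $\M$. The category $\Z$ is recovered as the category of $\hat\Theta$-$\hat\Theta$ bimodules in $\cT$, and its realization on $\N$ is the one induced by $F$.

The braiding and its opposite make $\Theta\otimes\lambda$ into a bimodule in two ways, for each $\lambda\in\Z$. These bimodules generate fusion subcategories $\cT^\pm\subset\cT$, and $F$ carries them to the $\alpha$-induced endomorphisms $\alpha^\pm_\lambda$. We choose the signs so that $\alpha^+_\lambda$ acts trivially on the algebras of $\D$ to the left of the localization interval of $\lambda$, and $\alpha^-_\lambda$ on those to the right \cite[Prop.\ 3.9]{LR95}. The operators $\varepsilon_{\nu,\lambda}$ induce the relative braiding between $\cT^-$ and $\cT^+$ \cite{BE99}, which makes the product a unitary tensor functor
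\[
m:\cT^-\boxtimes\cT^+\to\cT.
\]
The data $\cT$, $\hat\Theta$, $\cT^\pm$, $m$ depend only on $(\Z,\Theta)$.

\emph{Step 2: the realization is a product.} Localize all $\lambda\in\Z$ in a subinterval of $I_1$ to the right of $G$. This changes the realization of $\Z$ only by a unitary monoidal isomorphism. Then $\alpha^+_\lambda$ is trivial on $\cQ^-$, so it has the form $\id\otimes a_\lambda$ with $a_\lambda\in\End(\cQ^+)$. Intertwiners between such endomorphisms commute with $\cQ^-$ and lie in $\cQ^+$, and subobjects can be formed with isometries of $\cQ^+$. Hence the restriction of $F$ to $\cT^+$ is isomorphic to $\id\otimes F^+$, for a realization $F^+$ on $\cQ^+$. In the same way, localizing all $\nu\in\Z$ to the left of $G$, the restriction to $\cT^-$ is isomorphic to $F^-\otimes\id$, for a realization $F^-$ on $\cQ^-$.

With these localizations $\varepsilon_{\nu,\lambda}=1$. So the relative braiding becomes the identity between the commuting endomorphisms $\alpha^-_\nu$ and $\alpha^+_\lambda$. Therefore
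\begin{equation}\label{eq:product}
F\circ m\cong F^-\otimes F^+
\end{equation}
as unitary tensor functors. The right side is fully faithful, hence so is $m$. Since the braiding of $\Z$ is nondegenerate, every simple object of $\cT$ is contained in some $\alpha^-_\nu\alpha^+_\lambda$ \cite[Thm.\ 5.10]{BEK99}. So $m$ is an equivalence.

\emph{Step 3: an isomorphism on $I_1$.} By Proposition \ref{prop:izumi} there are isomorphisms $\Phi^\pm:\cQ^\pm\to\cQ^{\sharp\pm}$ intertwining $F^\pm$ and $F^{\sharp\pm}$. By (\ref{eq:product}), $\Phi=\Phi^-\otimes\Phi^+$ intertwines $F$ and $F^\sharp$. In particular it carries $F(\hat\Theta)$ to a Q-system unitarily equivalent to $F^\sharp(\hat\Theta)$. By Step 1 there is a unitary $u\in\M^\sharp$ such that $\Ad u\circ\Phi$ maps $\N$ onto $\N^\sharp$ and intertwines the realizations of $\Z$ on these two factors.

\emph{Step 4: extension across the point.} The isomorphism $\Phi^+$ is implemented by a unitary $W:L^2(\cQ^+)\to L^2(\cQ^{\sharp+})$ which intertwines the modular conjugations. Using Proposition \ref{prop:factor}(ii), define an isomorphism $\D(I_0)\to\D^\sharp(I_0)$ by
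\[
\Psi=\Ad(uJ^\sharp uJ^\sharp)\circ\big(\Phi^-\otimes\Ad W\otimes(\Ad J^\sharp\circ\Phi^-\circ\Ad J)\big).
\]
For $x\in\M$ we have $\Psi(x)=u\Phi(x)u^*$ and $\Psi(JxJ)=J^\sharp\Psi(x)J^\sharp$. The conjugation $J$ commutes with the Jones projection of the subnet $\cP$, so $J\cP(I_1)J=\cP(I_2)$, and likewise for $\cP^\sharp$. Thus $\Psi$ maps $\cP(I_k)$ onto $\cP^\sharp(I_k)$ for $k=1,2$. By strong additivity it does so for $k=0$.
\end{proof}

\begin{theorem}\label{thm:main}
For completely rational conformal nets $\A$ and $\B$ the following are equivalent.
\begin{itemize}\itemsep0mm
\item[(a)] The point inclusions of $\A$ and $\B$ are isomorphic.
\item[(b)] For every finite set $S\subset I_0$ there is an isomorphism of braided actions which carries the honest point of $\A$ at $p$ to that of $\B$, for all $p\in S$.
\item[(c)] $\DHR\{\A\}\simeq\DHR\{\B\}$, and there is an interface between $\A$ and $\B$.
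\end{itemize}
These conditions imply $c_\A=c_\B$. If $\A$ and $\B$ are commensurable, they hold if and only if $\DHR\{\A\}\simeq\DHR\{\B\}$.
\end{theorem}

\begin{proof}
Clearly (b) implies (a). Conversely, (a) implies (b) by (\ref{eq:weiner}) and Proposition \ref{prop:dhr}, after a diffeomorphism which moves the endpoints of $I_0$ and the points of $S$ to consecutive integers. Also (a) implies (c), by Propositions \ref{prop:dhr} and \ref{prop:interface}(ii). The last two statements will follow from Corollary \ref{cor:c} and Proposition \ref{prop:interface}(i). It remains to show that (c) implies (a).

Assume (c). The nets $\cP=\A\otimes\Bbar$ and $\cP^\sharp=\B\otimes\Bbar$ both have cuts. Identify their DHR categories by the given equivalence on the first factor and the identity on the second. The Longo--Rehren Q-system is Lagrangian, so Proposition \ref{prop:nonchiral} provides an isomorphism $\Psi$. Consider
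\[
\Psi\otimes\id:(\A\otimes\Bbar\otimes\B)(I_0)\to(\B\otimes\Bbar\otimes\B)(I_0).
\]
Let $\Lambda$ be the Longo--Rehren Q-system of the last two factors $\Bbar\otimes\B$, localized in $I_1$, and let $\D$ be the extension of $\Bbar\otimes\B$ which it defines. On the algebra of $I_1$, the map $\Psi\otimes\id$ carries $1\boxtimes\Lambda$ to a Q-system which is equivalent to $1\boxtimes\Lambda$ by a unitary localized in $I_1$. The same then holds on the algebra of $I_0$, because $\Psi\otimes\id$ matches the algebras of $I_2$, on which these endomorphisms act trivially.

For $k=0,1$, the algebra $(\A\otimes\D)(I_k)$ is obtained from $(\A\otimes\Bbar\otimes\B)(I_k)$ by adjoining one isometry, the same for both $k$, with relations prescribed by the Q-system \cite{LR95}. The same is true with $\B$ in place of $\A$. So $\Psi\otimes\id$ extends to an isomorphism between the point inclusions of $\A\otimes\D$ and $\B\otimes\D$.

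The net $\D$ has $\mu=1$, and it has a cut by Lemma \ref{lem:transfer}. By Proposition \ref{prop:factor} its point inclusion is trivial. By Proposition \ref{prop:absorb}, the point inclusions of $\A\otimes\D$ and $\B\otimes\D$ are therefore those of $\A$ and $\B$.
\end{proof}

Every positive definite even lattice $L$ gives a completely rational conformal net $\A_L$, whose central charge is the rank of $L$. Its sectors are automorphisms labelled by $L^*/L$, with spins $e^{\pi i(x,x)}$ \cite{DX06}.

\begin{corollary}\label{cor:lattice}
Two lattice nets $\A_{L_1}$ and $\A_{L_2}$ have isomorphic point inclusions if and only if $L_1$ and $L_2$ are in the same genus.
\end{corollary}

\begin{proof}
A pointed braided fusion category is determined by its quadratic form \cite{JS93}, and braided equivalences can be made unitary \cite{Reu23}. So the DHR categories are equivalent exactly when the discriminant forms are isomorphic. The rank and the discriminant form together are equivalent to the genus \cite[Cor.\ 1.9.4]{Nik79}. By Theorem \ref{thm:main} the condition is necessary.

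Conversely, lattices in the same genus are isometric over $\mathbb{Q}$ by the Hasse--Minkowski theorem. Hence they have isometric sublattices of finite index. The net of such a sublattice is the fixed point net of a finite abelian group. So $\A_{L_1}$ and $\A_{L_2}$ are commensurable, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{example}\label{ex:23}
Consider the even lattices with Gram matrices
\[
\begin{pmatrix}2&1\\1&12\end{pmatrix},\qquad\begin{pmatrix}4&1\\1&6\end{pmatrix}.
\]
Their discriminant groups are $\mathbb{Z}/23$, with spins $e^{2\pi ik^2/23}$ and $e^{2\pi i\cdot2k^2/23}$. These forms are isomorphic because $2\equiv5^2$ modulo $23$. So the two nets have isomorphic point inclusions. They have $c=2$ and a prime DHR category. The first lattice has two roots and the second has none, so the eigenspaces for $L_0=1$ have dimensions $4$ and $2$. Hence the nets are not isomorphic.

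A standard half-sided modular inclusion determines its strongly additive net \cite{GLW98}. Thus the triples $(\Omega,\A(1,\infty)\subset\A(0,\infty))$ of these two nets are inequivalent. Their underlying inclusions are unitarily equivalent, as one sees by passing to relative commutants in the point inclusions. This disproves \cite[Conj.\ 1.1]{Wei11}.
\end{example}

\begin{example}
The 24 Niemeier lattice nets have $\mu=1$ and are commensurable. The Moonshine net shares an index two subnet with the Leech lattice net \cite{KL06}. So all of these nets have the same point inclusion.
\end{example}

\section{Conclusions}\label{sec:concl}

The algebraic data considered here fall into three levels. The braided action, with all its abstract points, is equivalent to the DHR category. One honest point adds the central charge, and classifies nets up to equivalence of DHR categories and existence of an interface. Finitely many further honest points add nothing. The infinite sequence of points in Weiner's theorem \cite{Wei11} determines the net, and by Example \ref{ex:23} it cannot be replaced by a finite one.

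We have not shown that the point inclusion is determined by the pair $(\DHR\{\A\},c_\A)$ for all completely rational nets. By Theorem \ref{thm:main}, this is equivalent to the existence of an interface between any two nets with equivalent DHR categories and equal central charges. It holds for lattice nets by Corollary \ref{cor:lattice}. In general it would follow from the analogue for nets of the conjecture of M\"oller and Rayhaun that Witt equivalent chiral theories are orbifold equivalent \cite[Conj.\ 5.8]{MR24}. It is also close to the conjecture of \cite{JST26} that a theory without gravitational anomaly has lattice degrees of freedom. Since an interface need not be conformal, it may be easier to construct than a chain of finite index inclusions.

\end{document}
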